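\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\blacktriangleleft$}}{\end{proof}}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Optimal running times for graph and hypergraph bootstrap percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In $K_k^{(r)}$-bootstrap percolation, an $r$-set becomes an edge as soon as it is the only missing edge of some copy of $K_k^{(r)}$.
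We show that, for all $k>r\geq3$, the maximum running time of this process on $n$ vertices is $(\pi(K_k^{(r)}-e)+o(1))\binom nr$, where $\pi$ denotes the Tur\'an density.
The same formula holds for graphs with $k\geq5$, where it reads $(\frac{k-3}{k-2}+o(1))\binom n2$.
In particular, the $K_5$-process can run for $(1/3-o(1))n^2$ steps, which disproves the remaining case of a conjecture of Bollob\'as, Przykucki, Riordan and Sahasrabudhe.
\end{abstract}

\maketitle

\section{Introduction}

Let $H$ and $G_0$ be $r$-uniform hypergraphs, or \emph{$r$-graphs} for short.
The \emph{$H$-bootstrap percolation process}, which goes back to the work of Bollob\'as~\cite{Bol} on weak saturation, is the sequence $G_0,G_1,\dots$ in which $G_t$ arises from $G_{t-1}$ by adding every $r$-set whose addition creates a new copy of $H$.
The edges of $G_t$ are called \emph{infected}, and the \emph{running time} is the least $t$ with $G_t=G_{t+1}$.
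We write $M_H(n)$ for the largest running time over all $G_0$ on $n$ vertices.
When $H$ is the complete $r$-graph $K_k^{(r)}$ we write $M_k^r(n)$, or $M_k(n)$ if $r=2$.

The problem of determining these functions was raised by Bollob\'as.
For graphs, $M_3(n)=\lceil\log_2(n-1)\rceil$, while $M_4(n)=n-3$ by a theorem of Bollob\'as, Przykucki, Riordan and Sahasrabudhe~\cite{BPRS} and of Matzke~\cite{Mat}.
It was conjectured in~\cite{BPRS} that $M_k(n)=o(n^2)$ for every $k$.
Balogh, Kronenberg, Pokrovskiy and Szab\'o~\cite{BKPS} refuted this for $k\geq6$ and proved that $M_5(n)\geq n^{2-o(1)}$.
The case $k=5$ has remained open, and the survey of Fabian, Morris and Szab\'o~\cite{FMS} singles it out as a central question of the area.

For hypergraphs the order of magnitude is known.
The case $k\geq r+2$ of the next theorem is due to Noel and Ranganathan~\cite{NR}.
The case $k=r+1$ was proved by Espuny D\'iaz, Janzer, Kronenberg and Lada~\cite{EJKL} and, independently, by Hartarsky and Lichev~\cite{HL}.

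\begin{theorem}[\cite{NR,EJKL,HL}]
If $k>r\geq3$, then $M_k^r(n)=\Theta(n^r)$.
\end{theorem}

The constants in these lower bounds are small: the construction of~\cite{EJKL} gives $M_4^3(n)\geq(4/729-o(1))n^3$, and that of~\cite{HL} gives $M_{r+1}^r(n)\geq n^r/(2^{r+3}r^r)$.
The authors of~\cite{EJKL} asked for the limit of $M_k^r(n)/n^r$ for all $k>r\geq2$.
The first improvement on the trivial upper bound $\binom nr$ was obtained recently by Liu, Nie, Piga and Sch\"ulke~\cite{LNPS}.
Let $K_k^{(r)}-e$ denote $K_k^{(r)}$ with one edge removed, and let $\pi(F)=\lim_{n\to\infty}\operatorname{ex}(n,F)/\binom nr$ be the Tur\'an density of an $r$-graph $F$.
For cliques, their result is as follows.

\begin{theorem}[Liu, Nie, Piga and Sch\"ulke~\cite{LNPS}]\label{thm:upper}
If $k>r\geq2$, then $M_k^r(n)\leq(\pi(K_k^{(r)}-e)+o(1))\binom nr$.
\end{theorem}

We prove that this bound is attained by every hypergraph clique.

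\begin{theorem}\label{thm:hyper}
For all $k>r\geq3$, we have $M_k^r(n)=\bigl(\pi(K_k^{(r)}-e)+o(1)\bigr)\binom nr$.
\end{theorem}

Thus the limit exists, and evaluating it is exactly the Tur\'an problem for $K_k^{(r)}-e$.
That problem is open, and we do not solve it, but the known estimates now apply to running times.
For instance, $M_4^3(n)/\binom n3$ converges to a number between $2/7$ and $0.287$ by~\cite{FF,FRV}, and the limit of $M_{r+1}^r(n)/\binom nr$ is $1-\Theta(1/r)$ (see Section~\ref{sec:concl}).

For graphs, a different construction gives the same formula, and here the constant is explicit.

\begin{theorem}\label{thm:graph}
For all $k\geq5$, we have $M_k(n)=\bigl(\frac{k-3}{k-2}+o(1)\bigr)\binom n2$.
\end{theorem}

In particular, the conjecture of~\cite{BPRS} is false for $k=5$ as well.
Since the limit is $0$ when $r=2$ and $k\leq4$, Theorems~\ref{thm:hyper} and~\ref{thm:graph} answer the question of~\cite{EJKL} for all $k>r\geq2$.

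Our proofs use several earlier ideas.
Building slow processes from chains of cliques, and linking many chains into one, is the method of~\cite{BPRS,Mat,BKPS,FMS3}.
Raising the uniformity by running a process back and forth comes from~\cite{NR,HL}, and increasing $k$ by adding dominating vertices from~\cite{BKPS,NR}.
The graph construction relies on the rigidity of nearly orthogonal vectors, an idea that descends from Behrend~\cite{Beh} and was used to build dense graphs by Fox and Loh~\cite{FL} and by Alon, Moitra and Sudakov~\cite{AMS}.

Section~\ref{sec:tools} contains the tools common to all our constructions.
Theorem~\ref{thm:hyper} is proved in Section~\ref{sec:hyper} and Theorem~\ref{thm:graph} in Section~\ref{sec:graph}; these two sections are independent of each other.
We close with some remarks and open problems.

\section{Chains and wires}\label{sec:tools}

Fix $k>r\geq2$ and write $K^-=K_k^{(r)}-e$.
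A $k$-set is \emph{full} in an $r$-graph $G$ if it spans $\binom kr$ edges, and \emph{almost full} if it spans at least $\binom kr-1$.
We call $G$ \emph{closed} if all its almost full sets are full.
If $r\geq3$, then any two vertices of an almost full set lie in a common edge inside it, since $\binom{k-2}{r-2}\geq2$.
For completeness, we first give a short form of the argument of~\cite{LNPS}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Given a process with running time $T$, choose one edge added at each time $t\in[T]$, and let $F$ be the $r$-graph of chosen edges.
Let $S$ be almost full in $F$.
All $r$-subsets of $S$ are eventually infected, and the two infected last, say $g$ and $g'$, are infected at most one step apart.
We may assume that $g'\in E(F)$.
There are $\binom nr$ choices for $g$, then at most three for $g'$, and then at most $n^{k-r-1}$ for $S\supseteq g\cup g'$.
So $F$ has $O(n^{k-1})$ copies of $K^-$, and the supersaturation theorem~\cite{ES} gives $T\leq(\pi(K^-)+o(1))\binom nr$.
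\end{proof}

From now on we assume that $k\geq5$ if $r=2$.
Isolated vertices do not affect the process, so $M_k^r(n)$ is non-decreasing, and it suffices to build our examples on $n+o(n)$ vertices.

A \emph{timetable} for a closed $r$-graph $G$ is a function $\tau\colon E(G)\to\Z_{\geq0}$ such that, in every full set, the two largest values of $\tau$ (with multiplicity) differ by at most one.

\begin{lemma}\label{lem:time}
Let $\tau$ be a timetable for $G$, and let $G_0$ consist of the edges with $\tau=0$.
Then every edge $f$ of $G_t$ is an edge of $G$ with $\tau(f)\leq t$.
\end{lemma}

\begin{proof}
We use induction on $t$.
If $f$ completes a $k$-set $S$ at time $t+1$, then $S$ is almost full in $G$, hence full.
Its other edges have $\tau\leq t$, so $\tau(f)\leq t+1$.
\end{proof}

A \emph{chain system} is a closed $r$-graph in which some edges are declared \emph{live}, subject to two conditions.
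First, every full set contains either no live edge or exactly two.
Second, the \emph{transition graph}, in which two live edges are adjacent if they lie in a common full set, is a disjoint union of paths.
These paths are the \emph{chains}.

We shall join chains by wires.
Given distinct edges $f,f'$ of $G$, a \emph{wire} from $f$ to $f'$ is a sequence $v_1,\dots,v_u$ with $u=r+10k(k-r)$, whose first $r$ terms form $f$, whose last $r$ terms form $f'$, and whose other terms are distinct \emph{new} vertices outside $V(G)$.
Its \emph{windows} are the $k$-sets
\[Q_i=\{v_{i(k-r)+1},\dots,v_{i(k-r)+k}\}\qquad(0\leq i<10k),\]
and its \emph{joints} are the $r$-sets $Q_{i-1}\cap Q_i$.
To \emph{attach} the wire is to add all $r$-subsets of its windows as edges.
This creates no further edge inside $V(G)$.
Each joint contains a new vertex, and each window contains exactly two members of the sequence formed by $f$, the joints and $f'$, these two being consecutive.

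\begin{lemma}\label{lem:wire}
Let $G$ be a closed $r$-graph on $n$ vertices, and let $(f_j,f_j')$ be at most $n^{7/5}$ pairs of distinct edges, with each vertex in at most $n^{9/20}$ of the sets $f_j\cup f_j'$.
If $r=2$, suppose also that the union of these sets induces a triangle-free graph.
Then one can attach a wire from $f_j$ to $f_j'$ for every $j$, using $O(n^{19/20})$ new vertices in total, so that each edge containing a new vertex belongs to only one wire, and each almost full set containing a new vertex is a window.
In particular, the resulting $r$-graph is closed.
\end{lemma}

\begin{proof}
Put $\Delta=n^{9/20}$ and take a reservoir of $Cn^{19/20}$ new vertices, where $C$ is a large constant.
Let $W_j$ be the set of vertices assigned to wire $j$ so far; initially $W_j=f_j\cup f_j'$.
We fill the remaining positions one at a time.
When filling a position of wire $j$, we avoid the at most $un^{7/5}/\Delta$ vertices that already lie in $\Delta$ or more of the sets $W_i$.
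We also avoid the $O(\Delta^2)$ vertices that can be reached from $W_j$ by passing through at most two of the sets $W_i$.
A choice is always available, and at the end the following hold.
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} Two wires with a common new vertex have no other common vertex.
\item\label{W2} If three vertices, one of them new, lie pairwise in common wires, then they all lie in one wire.
\end{enumerate}
Indeed, a violation is a Berge cycle of length two or three through a new vertex, and the choice that completed this cycle would have been forbidden.

We also need the following observation.
\begin{enumerate}[label=(W\arabic*),resume]
\item\label{W3} If a subset $S$ of a wire contains a new vertex, and any two vertices of $S$ lie in a common edge, then $S$ is contained in a window.
\end{enumerate}
By~\ref{W1}, all vertices of $S$ share a window of this wire with the new vertex.
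So $S$ lies in a stretch of fewer than $2k$ consecutive positions, which is far from one of the two ends.
The first and last vertices of $S$ in this stretch share a window: by~\ref{W1} if one of them is new, and because they belong to the same end otherwise.
This window contains $S$.

Now let $S$ be almost full and let $w\in S$ be new.
If $r\geq3$, then the link of $w$ in $S$ is connected and covers $S\setminus\{w\}$.
By~\ref{W1}, all edges through $w$ in $S$ come from the same wire, and so $S$ is a window by~\ref{W3}.

If $r=2$, consider any $(k-1)$-clique containing a new vertex.
It has at most two old vertices, by the triangle-freeness assumption, and so at least two new ones.
By~\ref{W1} and~\ref{W2} it lies in one wire, and by~\ref{W3} in a window.
The set $S$ is the union of two $(k-1)$-cliques with $k-2\geq3$ common vertices.
One of the cliques contains $w$, so one of the common vertices is new.
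Hence both cliques lie in windows, and these belong to the same wire by~\ref{W1}.
Distinct windows of a wire share at most two vertices, so $S$ is a window.
\end{proof}

\begin{corollary}\label{cor:link}
Consider a chain system on $n$ vertices with at most $n^{7/5}$ chains.
On the $j$th chain choose two live edges at distance $\ell_j$, called its \emph{ports}.
Suppose that each vertex lies in at most $n^{9/20}$ ports and, if $r=2$, that the union of the ports induces a triangle-free graph.
Then $M_k^r(n+o(n))\geq\sum_j\ell_j$.
\end{corollary}

\begin{proof}
Use Lemma~\ref{lem:wire} to attach a wire from the second port of each chain to the first port of the next, and declare the joints live.
Every full set still contains zero or two live edges, and the transition graph is now a tree.
Let $\tau$ be the distance from the very first port on live edges, and $0$ on all other edges.
This is a timetable, and starting from $\tau^{-1}(0)$ every live edge is eventually infected.
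The very last port has $\tau\geq\sum_j\ell_j$, so Lemma~\ref{lem:time} applies.
\end{proof}

\section{Optimal running times for hypergraphs}\label{sec:hyper}

Since $\operatorname{ex}(m,K^-)/m^r\to\pi(K^-)/r!$ as $m\to\infty$, Theorem~\ref{thm:hyper} follows from Theorem~\ref{thm:upper} and the next statement.

\begin{proposition}\label{prop:main}
Let $k>r\geq3$, and let $P$ be a $K^-$-free $r$-graph on $[m]$.
Then $M_k^r(n)\geq(|E(P)|/m^r-o(1))n^r$.
\end{proposition}

We start with an informal description.
Replace each vertex $i$ of $P$ by a \emph{part} $V_i$ of size about $n/m$.
The aim is to infect almost all edges of the resulting blow-up, one at a time.
The basic move, as in the beachball construction of~\cite{NR}, fixes $r-1$ vertices and slides the last one along a path inside its part.
This needs only $O(n^{r-1})$ initial edges, namely those containing two consecutive vertices of the path.

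There are two difficulties.
The first is to pass from each slide to the next using only $o(n)$ auxiliary vertices, which we do in Section~\ref{sec:tracks}.
The second is that the initial edges serving one edge of $P$ must not react with the rest of the blow-up.
This is easy to arrange unless $r=3$ and $k\leq5$, and those two cases each need a further idea.

\subsection{Tracks}\label{sec:tracks}

In the next lemma, cliques are cliques of an ordinary graph.

\begin{lemma}\label{lem:track}
Fix $d\geq1$.
Let $V_1,\dots,V_d$ be disjoint sets of size $s\geq2$, and let $R$ be a Hamilton path on $V_1$.
There are a graph $\Gamma$ on $V_1\cup\dots\cup V_d\cup W$, where $|W|=O(\sqrt s)$, and distinct $d$-cliques $f_0,\dots,f_T$ of $\Gamma$, where $T\geq s^d-1$, with the following properties.
\begin{enumerate}[label=$(\mathrm{T}\arabic*)$]
\item\label{T1} $\Gamma-W$ is the union of $R$ and the complete $d$-partite graph on $V_1,\dots,V_d$.
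\item\label{T2} The sets $f_{t-1}\cup f_t$ for $t\in[T]$, called \emph{steps}, are distinct $(d+1)$-cliques.
Every clique properly containing $f_t$ is one of the steps $f_{t-1}\cup f_t$ and $f_t\cup f_{t+1}$.
\item\label{T3} No $f_t$ contains two vertices of $V_1$, and no vertex of $W$ has two neighbours in $V_1$.
\end{enumerate}
\end{lemma}

We call $\Gamma$, together with the sequence $(f_t)$, a \emph{track along $R$}.

\begin{proof}
For $d=1$, let $\Gamma=R$ and list its vertices in order.
Given a track $\Gamma$ for $d$, add an independent set $V_{d+1}=\{b_1,\dots,b_s\}$ joined to all of $\Gamma$.
We run through the cliques $f_t\cup\{b_j\}$ for $j=1,\dots,s$, with $t$ increasing when $j$ is odd and decreasing when $j$ is even.
Between $b_j$ and $b_{j+1}$ we make a \emph{turn}, which takes place at $f_T$ if $j$ is odd and at $f_0$ if $j$ is even.
Give the turns distinct labels in $[q]^2$, where $q=\lceil\sqrt s\rceil$.

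Do the following separately for each $f\in\{f_0,f_T\}$.
Fix $a\in f$ and put $g=f\setminus\{a\}$.
Add to $W$ vertices $u_1,\dots,u_q$ joined to $f$ and vertices $v_1,\dots,v_q$ joined to $g$.
If the turn from $b_j$ to $b_{j+1}$ is at $f$ and has label $(\alpha,\beta)$, then join $u_\alpha$ to $v_\beta$, join both to $b_j$ and $b_{j+1}$, and insert the cliques
\[g\cup\{u_\alpha,b_j\},\qquad g\cup\{u_\alpha,v_\beta\},\qquad g\cup\{u_\alpha,b_{j+1}\}\]
between $f\cup\{b_j\}$ and $f\cup\{b_{j+1}\}$.

The new sequence has at least $s^{d+1}$ terms.
Its terms are distinct, as are its steps, and~\ref{T1} and~\ref{T3} are immediate.
Each $b_j$ takes part in at most one turn at $f_0$ and at most one at $f_T$, so the common neighbours of the terms are as follows.
\begin{itemize}
\item For $f_t\cup\{b_j\}$, they are the common neighbours of $f_t$ in $\Gamma$, together with $u_\alpha$ if $b_j$ takes part in a turn at $f_t$ with label $(\alpha,\beta)$.
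\item For $g\cup\{u_\alpha,b_j\}$ and for $g\cup\{u_\alpha,b_{j+1}\}$, they are $a$ and $v_\beta$.
\item For $g\cup\{u_\alpha,v_\beta\}$, they are $b_j$ and $b_{j+1}$.
\end{itemize}
In each case these vertices are non-adjacent and give exactly the steps to the preceding and following terms.
This proves~\ref{T2}.
\end{proof}

\subsection{The case $r\geq4$ or $k\geq6$}

\begin{proof}[Proof of Proposition~\ref{prop:main} when $r\geq4$ or $k\geq6$]
Take parts $V_1,\dots,V_m$ of size $s=\lfloor n/m\rfloor$.
For each $p\in E(P)$ choose a Hamilton path $R_p$ on $V_{\min p}$, so that all these paths are edge-disjoint; this is possible for large $n$.
Take a track along $R_p$ on the parts $V_i$ with $i\in p$, using a private auxiliary set $W_p$.
Add a private set $C_p$ of $k-r-1$ vertices joined to each other and to the whole track, and call the resulting graph $\Gamma_p$.
The edges of $G$ are the $r$-sets that are cliques in some $\Gamma_p$.
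The live edges are the cliques $f_t$ of all the tracks.

\begin{claim}\label{cl:generic}
Every almost full set $S$ of $G$ is a clique in some $\Gamma_p$.
\end{claim}

\begin{claimproof}
Suppose first that $S$ has two vertices $y,z$ in the same part $V_j$, and take $j$ maximal with this property.
Then $yz$ is an edge of $R_p$ for a unique $p$, and $j=\min p$.
Every edge of $G$ through $y$ and $z$ is a clique of $\Gamma_p$.
By~\ref{T1} and~\ref{T3}, its other vertices lie in
\[U=C_p\cup\bigcup_{i\in p\setminus\{j\}}V_i,\]
the common neighbourhood of $y$ and $z$ in $\Gamma_p$.
By the choice of $j$, the set $S$ has at most one vertex in each part contained in $U$.
So it suffices to show that $S\setminus\{y,z\}\subseteq U$.

If $r\geq4$, this holds because any three vertices of $S$ lie in a common edge.
Let $r=3$, and suppose that $v\in S\setminus\{y,z\}$ is not in $U$.
Then $yzv$ is the only missing triple of $S$, and the other $k-3\geq3$ vertices of $S$ lie in $U$.
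One of them, say $w$, belongs to $C_p$.
The edges $wyv$ and $wzv$ are then cliques of $\Gamma_p$, so $v\in U$, a contradiction.

Now suppose that $S$ meets each part at most once.
As $P$ is $K^-$-free, $S$ contains a vertex of $W_p\cup C_p$ for some $p$, and therefore $S\subseteq V(\Gamma_p)$.
Each pair in $S$ lies in an edge of $G$.
Such a pair either contains a vertex of $W_p\cup C_p$ or meets two different parts of $\Gamma_p$, and in both cases it is an edge of $\Gamma_p$.
\end{claimproof}

A live edge of $\Gamma_p$ either meets $W_p$ or has one vertex in each part of $\Gamma_p$, so it is a clique of no other $\Gamma_{p'}$.
By Claim~\ref{cl:generic} and~\ref{T2}, the full sets containing it consist of $C_p$ and one of the adjacent steps.
Thus $G$ is a chain system on at most $n+o(n)$ vertices, with $|E(P)|$ chains, each of length at least $s^r-1$.
Apply Corollary~\ref{cor:link} with the ends of the chains as ports.
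\end{proof}

\subsection{The case $K_4^{(3)}$}

Here, if $x$ and $x'$ lie in the same part, an infected triple $xx'a$ infects $xx'c$ as soon as $xac$ and $x'ac$ are infected.
So the triples through $xx'$ cannot be confined to one track.
We therefore treat the parts in order, and switch on the triples needed for sliding in $V_i$ only when the turn of $V_i$ comes.

\begin{proof}[Proof of Proposition~\ref{prop:main} when $r=3$ and $k=4$]
Take parts $V_1,\dots,V_m$ of size $s=\lfloor n/m\rfloor$, and fix a Hamilton path $R_i$ on each $V_i$.
For $p\in E(P)$, let $\Gamma_p$ be a track along $R_{\min p}$ on the three parts of $p$, with a private auxiliary set $W_p$.
Its distinguished triangles $f^p_0,\dots,f^p_T$ are called \emph{live}, where $T\geq s^3-1$ is the same for all $p$.

For each $i<j$, the \emph{$(i,j)$-switch} is a clique on four further vertices $z,z',y_1,y_2$.
We join $z$ to $V_i\cup V_j$ and $z'$ to $V_i$.
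We join $y_1$ and $y_2$ to the vertices in odd and even positions along $R_i$, respectively.
Let $\Gamma$ be the union of the complete multipartite graph on $V_1,\dots,V_m$, the paths $R_i$, the tracks and the switches.
The edges of $G$ are the triangles of $\Gamma$, except those meeting three different parts whose indices do not form an edge of $P$.

The $3$-graph $G$ is closed.
Indeed, an almost full set is a clique of $\Gamma$, so if it is not full then it consists of an excluded triangle and a vertex $v$.
If $v$ is outside the parts, then its neighbours meet three parts only when these form an edge of $P$, which is a contradiction.
If $v$ is in one of the three parts of the triangle, then a second triangle is excluded.
If $v$ is in a fourth part, then $P$ contains $K^-$.

List $E(P)$ as $p_1,\dots,p_h$ with $\min p_1\leq\dots\leq\min p_h$, and let $\theta_i=T\cdot|\{p\in E(P):\min p<i\}|$.
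The edges of $R_i$, and the pair $zz'$ of each $(i,j)$-switch, have \emph{delay} $\theta_i$.
All other pairs, including all pairs in live triangles, have delay $0$.
Define $\tau$ on $E(G)$ as follows.
\begin{itemize}
\item For live triangles, $\tau(f_t^{p_g})=(g-1)T+t$.
\item For the vertex $z'$ of an $(i,j)$-switch and $xx'\in E(R_i)$, we put $\tau(z'xx')=0$.
\item For every other edge, $\tau$ is the largest delay of its three pairs.
\end{itemize}
If $i=\min p$ and $j>i$, then $\theta_i\leq\tau(f_t^p)\leq\theta_j$ for all $t$.

\begin{claim}
The function $\tau$ is a timetable for $G$.
\end{claim}

\begin{claimproof}
Let $S$ be a full set.
Suppose first that $S$ contains the vertex $z'$ of an $(i,j)$-switch.
The graph $\Gamma[V_i\cup\{y_1,y_2\}]$ is bipartite, so $z\in S$.
The largest value of $\tau$ in $S$ is then $\theta_i$, attained by both triples through $zz'$.

Otherwise, let $\theta$ be the largest delay in $S$.
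The triples of $S$ that are not live have $\tau\leq\theta$, and if $\theta>0$ then two of them have $\tau=\theta$.
So we may assume that $S$ contains a live triangle $f$ of some $\Gamma_p$.
Then $S\subseteq V(\Gamma_p)$.
This is clear if $f$ meets $W_p$.
If not, then $f$ meets all three parts of $p$, so a fourth vertex outside the parts must be in $W_p$, while one in a fourth part would give $K_4^{(3)}\subseteq P$.
In particular, all live triangles in $S$ belong to $\Gamma_p$.

Let $i=\min p$.
If $S$ is a clique of $\Gamma_p$, then it is a step, and its two live triangles have consecutive values, both at least $\theta_i\geq\theta$.
If not, then $S$ contains an edge of some $R_j$ with $j>i$.
Hence $\theta\geq\theta_j$, and $\theta$ is the largest value in $S$ and is attained twice.
\end{claimproof}

By Lemma~\ref{lem:wire}, attach a wire from $f_T^{p_g}$ to $f_0^{p_{g+1}}$ for each $g<h$.
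Whenever $\theta_i=gT>0$, also attach a wire from $f_T^{p_g}$ to the triple $zz'y_1$ of each $(i,j)$-switch.
The two ends of each wire have the same value $gT$.
Give this value to its joints and the value $0$ to its other edges.
We still have a closed $3$-graph with a timetable, on at most $n+o(n)$ vertices.

It remains to check that $f_T^{p_h}$ is eventually infected when we start from $\tau^{-1}(0)$.
Once $zz'y_1$ is infected in an $(i,j)$-switch, the following triples become infected in turn:
\begin{itemize}
\item $zz'y_2$, through $\{z,z',y_1,y_2\}$;
\item $zz'x$ for all $x\in V_i$, through $\{z,z',y_1,x\}$ or $\{z,z',y_2,x\}$;
\item $zxx'$ for all $xx'\in E(R_i)$, through $\{z,z',x,x'\}$;
\item $xx'a$ for all $xx'\in E(R_i)$ and $a\in V_j$, through $\{z,x,x',a\}$.
\end{itemize}
If $\theta_i=0$, these triples are infected from the start.
Let $i=\min p_g$.
By~\ref{T1} and~\ref{T3}, every triple in a step of $\Gamma_{p_g}$ is live, or has $\tau=0$, or is of the last type above for some $j\in p_g\setminus\{i\}$.
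By induction on $g$, all live triangles of $\Gamma_{p_g}$ are therefore infected.
Lemma~\ref{lem:time} shows that the running time is at least $hT\geq|E(P)|(s^3-1)$.
\end{proof}

\subsection{The case $K_5^{(3)}$}

If $P$ contains $K_4^{(3)}$, sliding a single vertex may infect triples outside the blow-up.
We move two vertices at once instead.
All the initial edges will contain a pair from a sparse set of special pairs, and we give up the edges of the blow-up through those pairs.

\begin{proof}[Proof of Proposition~\ref{prop:main} when $r=3$ and $k=5$]
Doubling every vertex of $P$ preserves both $K^-$-freeness and the ratio $|E(P)|/m^3$.
After doubling, pair each edge with the edge obtained by keeping its first vertex and replacing the other two by their twins.
We may thus assume that $E(P)$ is partitioned into $h$ \emph{bowties} $\{i_0i_1i_2,\,i_0i_3i_4\}$, each with five distinct vertices.

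Let $q$ be a large constant, and place $q^2$ \emph{blocks} over each vertex of $P$.
For each bowtie $\beta$, label the blocks over each of $i_1,\dots,i_4$ by a uniformly random bijection with $[q]^2$, all choices being independent.
A \emph{$\beta$-frame} is a tuple $(B_0,\dots,B_4)$ of blocks over $i_0,\dots,i_4$ in which $B_1,B_2,B_3,B_4$ have labels of the form
\[(z_1,z_2),\qquad(z_3,z_4),\qquad(z_1,z_3),\qquad(z_2,z_4).\]
There are $q^6$ such frames, and each is determined by $B_0B_1B_2$ and also by $B_0B_3B_4$.
The other eight triples of a frame each contain one of the \emph{side pairs} $B_1B_3$, $B_1B_4$, $B_2B_3$, $B_2B_4$.
A pair of blocks is \emph{$\beta$-special} if it is a side pair of some $\beta$-frame.
Note that a tuple over $i_0,\dots,i_4$ whose four side pairs are $\beta$-special is a $\beta$-frame.

A $\beta$-frame is \emph{good} if none of its pairs is $\beta'$-special for any $\beta'\neq\beta$.
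A given pair is $\beta'$-special with probability at most $1/q$.
So we can fix the labels in such a way that at least $(1-10h/q)hq^6$ frames are good.
Let $P^*$ consist of all triples of blocks contained in good frames.

\begin{claim}\label{cl:frames}
Every almost full set $S$ of $P^*$ is a good frame.
\end{claim}

\begin{claimproof}
The blocks of $S$ lie over distinct vertices of $P$.
Since $P$ is $K^-$-free, $S$ contains a $\beta$-special pair for some $\beta$; by symmetry, say it is $B_1B_3$, over $i_1i_3$.
A triple of $P^*$ containing a $\beta$-special pair can come only from a good $\beta$-frame.
At least two triples of $S$ through $B_1B_3$ are present, so one of them has its third block over $i_2$ or $i_4$.
This gives a second $\beta$-special pair in $S$.
A block of $S$ not lying over $\beta$ would now be in two missing triples, so $S=(B_0,\dots,B_4)$ lies over $\beta$.

Each triple in $\{B_1,\dots,B_4\}$ contains two side pairs.
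If the triple is present and one of the two is $\beta$-special, then so is the other.
The four triples link the four side pairs in a cycle, and at most one triple is missing.
Hence all side pairs are $\beta$-special, and $S$ is a $\beta$-frame.
Finally, each pair of $S$ lies in at least two triples of $S$ that contain a side pair.
One of these is present, so the pair lies in a good $\beta$-frame.
Thus $S$ is good.
\end{claimproof}

Now let $s=(1-o(1))n/(mq^2)$ be a prime, and make each block a copy of $\Z_s$.
Let $\phi(x,y)=(x+y,x-y)$.
Enumerate $\Z_s^2$ as $\xi_1,\dots,\xi_{s^2}$ by repeatedly adding $(1,2)$ for $s-1$ steps and then $(7,21)$ for one step; this visits every point, as the two vectors form a basis.
Let $\mathcal H\subseteq\Z_s^4$ consist of the quadruples $(\xi_t,\phi(\xi_t))$ for $t\leq s^2$ and $(\xi_{t+1},\phi(\xi_t))$ for $t<s^2$.

\begin{claim}\label{cl:quad}
If three of the four three-coordinate projections of $(\xi,\eta)\in\Z_s^2\times\Z_s^2$ extend to members of $\mathcal H$, then $(\xi,\eta)\in\mathcal H$.
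\end{claim}

\begin{claimproof}
Call $\delta=(\delta_1,\delta_2)=\xi-\phi^{-1}(\eta)$ the \emph{defect} of $(\xi,\eta)$.
Members of $\mathcal H$ have defect $(0,0)$, $(1,2)$ or $(7,21)$.
The four projections determine the four linear forms $\delta_1$, $\delta_2$, $\delta_1+\delta_2$ and $\delta_1-\delta_2$, one each.
Any two of these forms are independent, and any three satisfy a relation with coefficients in $\{\pm1,\pm2\}$.
Their values are $1,2,3,-1$ at $(1,2)$ and $7,21,28,-14$ at $(7,21)$.

If the three members of $\mathcal H$ had three different defects, such a relation would make $s$ divide the sum of two integers with absolute values in $[1,6]$ and $[7,56]$.
This is impossible for large $s$.
So two of the members have the same defect, which agrees with $\delta$ in two forms and therefore equals $\delta$.
A quadruple is determined by its defect and any three coordinates, so $(\xi,\eta)$ equals these members.
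\end{claimproof}

For each good frame, each $v\in B_0$ and each member of $\mathcal H$, viewed in $B_1\times\dots\times B_4$, we obtain a $5$-set of vertices.
Let $G$ consist of all triples contained in these sets.
An almost full set of $G$ meets five different blocks, which form a good frame by Claim~\ref{cl:frames}.
It is then one of our $5$-sets by Claim~\ref{cl:quad}.
So $G$ is closed.

Declare live the triples in $B_0\times B_1\times B_2$ and in $B_0\times B_3\times B_4$, for every good frame.
Such a triple of blocks contains no special pair and determines its frame.
Hence $G$ is a chain system with one chain for each good frame and each $v\in B_0$, namely
\[(v,\xi_1),\ (v,\phi(\xi_1)),\ (v,\xi_2),\ \dots,\ (v,\phi(\xi_{s^2})).\]
Regarding $v$ as an element of $[s]$, take $(v,\xi_v)$ and $(v,\xi_{s^2-s+v})$ as the ports of this chain.
The first $s$ points $\xi_t$ form a line in direction $(1,2)$, as do the last $s$, so every vertex lies in $O(1)$ ports.
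There are $O(n)$ chains, and Corollary~\ref{cor:link} gives a running time of at least
\[(1-10h/q)\,hq^6\cdot s\cdot2(s^2-s)=(1-10h/q-o(1))\,\frac{|E(P)|}{m^3}\,n^3.\]
Since $q$ can be arbitrarily large, this completes the proof.
\end{proof}

\section{Optimal running times for graphs}\label{sec:graph}

We shall infect almost all edges of a complete $(k-2)$-partite graph.
A typical step passes from an edge $xy$ to an edge $xz$, where $x+y+z=0$ in a suitable group.
For $k=5$, the triangle $xyz$ has to be completed to a $K_5$ by two dummy vertices.
The graph has $\Theta(n^3)$ triangles, and a dummy vertex must be able to recognise the relevant ones from its neighbourhood alone.

To achieve this, we take the group $\Z_b^{2\ell}$ and keep only the edges between nearly orthogonal vectors, which are almost all of them.
A dummy vertex records the carry vector $p=x+y+z$, computed over the integers, together with the norms of $x,y,z$ and their inner products with $p$.
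For any triangle in its neighbourhood, near-orthogonality then forces $x+y+z$ to be close to $p$, and a short checksum turns this into an equality.
When $b$ is large, there are far fewer carry vectors than group elements, so few dummy vertices are needed.

\subsection{A dense gadget for $K_5$}

\begin{lemma}\label{lem:gadget}
There is an odd integer $b$ such that the following holds for large $\ell$, where $\Omega=\Z_b^{2\ell}$ and $N=|\Omega|$.
There are a set $\mathcal T$ of $(1-o(1))N^2$ triples $(x,y,z)\in\Omega^3$ with $x+y+z=0$, invariant under permuting the entries, and a $5$-partite graph $J$ with classes $X,Y,Z,D_1,D_2$, such that:
\begin{enumerate}[label=$(\mathrm{J}\arabic*)$]
\item\label{J1} $X$, $Y$ and $Z$ are copies of $\Omega$, and $|D_1|,|D_2|\leq N^{0.54}$;
\item\label{J2} $J$ is the union of $5$-cliques $Q(x,y,z)$, one for each $(x,y,z)\in\mathcal T$, where $Q(x,y,z)$ contains $x\in X$, $y\in Y$ and $z\in Z$;
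\item\label{J3} every $5$-set spanning at least nine edges of $J$ is one of these cliques.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b=20^{13}+1$.
Represent the elements of $\Omega$ by integer vectors with entries of absolute value at most $(b-1)/2$; in this proof, vectors are added over the integers.
Write $v^1,v^2\in\Z^\ell$ for the two halves of $v\in\Z^{2\ell}$.
Let $\mathcal T$ consist of the triples with $x+y+z\equiv0\pmod b$ such that
\begin{equation}\label{eq:orth}
|\ip{x^h}{y^h}|,\ |\ip{x^h}{z^h}|,\ |\ip{y^h}{z^h}|\leq\ell^{2/3}\qquad\text{for }h=1,2.
\end{equation}
In a random triple with $x+y+z\equiv0$, any two entries are independent and uniform, so each of these inner products has mean $0$ and variance $O(\ell)$.
By Chebyshev's inequality, $|\mathcal T|=(1-o(1))N^2$.

Call $v\in\Z^\ell$ \emph{short} if $\|v\|^2\leq12\ell^{2/3}$.
There are at most $(2\ell+1)^{12\ell^{2/3}}$ short vectors.
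Choose a prime $q=e^{o(\ell)}$ larger than this bound.
A random homomorphism $\Z^\ell\to\Z_q$ vanishes on a given non-zero short vector with probability $1/q$.
So we can fix a homomorphism $\sigma\colon\Z^\ell\to\Z_q$ that vanishes on none of them.

The \emph{colour} of a triple with $x+y+z\equiv0\pmod b$ is $\kappa=(p,\chi_p(x),\chi_p(y),\chi_p(z))$, where
\[p=x+y+z\in\{-b,0,b\}^{2\ell}\qquad\text{and}\qquad\chi_p(v)=\bigl(\sigma(v^h),\,\|v^h\|^2,\,\ip{v^h}{p^h}\bigr)_{h=1,2}.\]
There are $9^\ell e^{o(\ell)}\leq10^\ell$ colours.
Taking squared norms in $x^h+y^h=p^h-z^h$ shows that the colour determines $\ip{x^h}{y^h}$, and likewise the other inner products in~\eqref{eq:orth}.
So $\mathcal T$ is a union of colour classes.

For $(x,y,z)\in\mathcal T$ of colour $\kappa$, define the \emph{dummy} vertices $d_h=(h,\kappa,x^h-y^h)$ for $h=1,2$, and put $Q(x,y,z)=\{x,y,z,d_1,d_2\}$.
Let $D_h$ be the set of all vertices $d_h$ arising in this way, and let $J$ be the union of the cliques $Q(x,y,z)$.
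Then~\ref{J2} holds, and so does~\ref{J1}, since $|D_h|\leq10^\ell(2b)^\ell\leq N^{0.54}$.
Adjacent dummies have the same colour.

Fix a colour $\kappa$, with first entry $p$, and fix $h\in\{1,2\}$.
To vertices $x\in X$, $y\in Y$, $z\in Z$ and $(h,\kappa,u)\in D_h$ we associate the vectors
\[w_1=x^h,\qquad w_2=y^h,\qquad w_3=z^h-p^h,\qquad w_4=u.\]
In a clique $Q(x,y,z)$ of colour $\kappa$, these vectors satisfy
\begin{equation}\label{eq:rel}
w_1+w_2+w_3=0,\quad w_1-w_2-w_4=0,\quad 2w_1+w_3-w_4=0,\quad 2w_2+w_3+w_4=0.
\end{equation}
There is one relation for each choice of three indices, and any two of the relations imply the others.

\begin{claim}\label{cl:rigid}
Suppose that a clique of $J$ contains a dummy of colour $\kappa$ and meets three of the classes $X,Y,Z,D_h$.
Then the vectors of these three vertices satisfy the corresponding relation in~\eqref{eq:rel}.
\end{claim}

\begin{claimproof}
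Write the relation as $\sum_i\lambda_iw_i=0$.
Let $v_1,\dots,v_4$ be the vectors of some clique $Q(\cdot,\cdot,\cdot)$ of colour $\kappa$, so that $\sum_i\lambda_iv_i=0$.
The values $\sigma(v_i)$ and $\ip{v_i}{v_j}$ depend only on $\kappa$.

Each of our three vertices lies in a clique $Q(\cdot,\cdot,\cdot)$ of colour $\kappa$, so $\sigma(w_i)=\sigma(v_i)$ and $\|w_i\|=\|v_i\|$.
The same is true of each edge at the vertex of $D_h$, if there is one, so $\ip{w_i}{w_4}=\ip{v_i}{v_4}$.
Every edge between two of $X,Y,Z$ satisfies the bound in~\eqref{eq:orth}, and the inner products with $p^h$ are prescribed by $\kappa$.
Hence $|\ip{w_i}{w_j}-\ip{v_i}{v_j}|\leq2\ell^{2/3}$ for $i<j\leq3$.
It follows that
\[\Bigl\|\sum_i\lambda_iw_i\Bigr\|^2=\Bigl\|\sum_i\lambda_iw_i\Bigr\|^2-\Bigl\|\sum_i\lambda_iv_i\Bigr\|^2\leq4\ell^{2/3}\sum_{i<j\leq3}|\lambda_i\lambda_j|\leq12\ell^{2/3}.\]
So $\sum_i\lambda_iw_i$ is short.
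Its image under $\sigma$ is $\sigma(\sum_i\lambda_iv_i)=0$, and therefore it vanishes.
\end{claimproof}

\begin{claim}\label{cl:K4}
If $x\in X$, $y\in Y$, $z\in Z$ and a dummy $d$ form a clique, then $(x,y,z)\in\mathcal T$ and $d\in Q(x,y,z)$.
\end{claim}

\begin{claimproof}
Let $d=(h,\kappa,u)$.
Claim~\ref{cl:rigid}, applied in both halves, gives $x+y+z=p$.
As $x,y,z$ are adjacent to $d$, their values of $\chi_p$ are those listed in $\kappa$.
So $(x,y,z)$ has colour $\kappa$ and lies in $\mathcal T$.
Applying Claim~\ref{cl:rigid} to $x,y,d$ gives $u=x^h-y^h$.
\end{claimproof}

We now prove~\ref{J3}.
Let $S$ span at least nine edges, and choose distinct $a,a'\in S$ such that $S\setminus\{a\}$ and $S\setminus\{a'\}$ are cliques.

\textbf{Case 1:} one of the two cliques has the form $\{x,y,z,d\}$.
By Claim~\ref{cl:K4}, it lies in $Q=Q(x,y,z)$.
The fifth vertex $v$ of $S$ is adjacent to at least three of its vertices.
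If $v$ is adjacent to $x,y,z$, then $v\in Q$ by Claim~\ref{cl:K4}.
Otherwise, $v$ is adjacent to $d$ and to two of $x,y,z$.
It cannot lie in the class of the third, since by Claim~\ref{cl:K4} it would then equal that vertex.
So $v$ is a dummy of the same colour as $d$, and Claim~\ref{cl:rigid} shows that its vector is that of the corresponding dummy of $Q$.
Thus $S=Q$.

\textbf{Case 2:} both cliques contain two dummies.
Then all dummies in $S$ have the same colour $\kappa$.
If $a$ and $a'$ were in the same class, Claim~\ref{cl:rigid} would give $a=a'$; here we use one half if the class is $D_h$, and both halves if it is $X$, $Y$ or $Z$.
So $a$ and $a'$ lie in two different classes among $X,Y,Z$, and $S=\{x,y,z,d_1,d_2\}$.
For each $h$, Claim~\ref{cl:rigid} gives two of the relations in~\eqref{eq:rel}, and hence all four.
Thus $x+y+z=p$, the triple $(x,y,z)$ has colour $\kappa$, and $S=Q(x,y,z)$.
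\end{proof}

\subsection{Assembling the gadgets}

We use many copies of $J$, each of which transfers the infection from one pair of blocks to the next.
This produces many long parallel chains, which we then join by wires.

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Since $K_k-e$ has chromatic number $k-1$, the upper bound follows from Theorem~\ref{thm:upper} and the Erd\H os--Stone theorem.
For the lower bound, put $m=k-2\geq3$ and fix $L\geq2$.
Choose $\ell$ so that $N=b^{2\ell}=\Theta(n^{0.69})$, and let $s=\lfloor n/(mLN)\rfloor=\Theta(n^{0.31})$.
Take $mLs$ disjoint copies of $\Omega$, called \emph{blocks}.
Arrange them in $m$ \emph{parts}, indexed modulo $m$, and $L$ \emph{layers}, with $s$ blocks for each combination of a part and a layer.

For every two layers we define a \emph{route}.
This is an ordering of all $m(m-1)s^2$ pairs $(A,B)$ in which $A$ is a block of the lower layer and $B$ is a block of the higher layer in a different part.
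Fix a block $B_i^*$ of the higher layer in each part $i$.
List the $ms$ blocks $A$ so that their parts are $1,2,\dots,m,1,2,\dots$, and go through the \emph{rows} $\{(A,B)\}_B$ in this order.
If $A$ is in part $i$, order its row by cycling $s$ times through the other $m-1$ parts, beginning at $B_{i+1}^*$ and ending at $B_{i+2}^*$.
The next row then begins at $B_{i+2}^*$.

Consequently, any two consecutive pairs of a route can be written as $\{X,Y\}$ and $\{X,Z\}$, where $X,Y,Z$ lie in three different parts and $Y,Z$ lie in the same layer.
The set $\{X,Y,Z\}$ determines these two pairs.
For each such transition, place a copy of $J$ on $X,Y,Z$ with private sets $D_1,D_2$.
Add $k-5$ further private vertices, joined to each other and to the whole copy, and call the result a \emph{unit}.
Let $G$ be the union of all units.
The number of private vertices is $O(s^2N^{0.54})=o(n)$.
Because $\mathcal T$ is invariant under permutations, units sharing two blocks agree on the edges between them.
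So each unit is an induced subgraph of $G$.

\begin{claim}\label{cl:units}
Every almost full set $S$ of $G$ consists of a clique $Q(x,y,z)$ of some unit together with the $k-5$ further vertices of that unit.
\end{claim}

\begin{claimproof}
The set $S$ is the union of two $(k-1)$-cliques with $k-2\geq3$ common vertices.
The blocks induce a $(k-2)$-partite graph, so each of the two cliques contains a private vertex and hence lies in a unit.
If these units were different, the common vertices would lie in three different blocks shared by both units, which is impossible.
So $S$ lies in one unit and has at least five vertices in its copy of $J$.
Any five of these form a clique $Q(x,y,z)$ by~\ref{J3}.
As $J$ is $5$-partite, there are exactly five.
\end{claimproof}

Declare live the edges of $G$ between blocks of different layers.
By Claim~\ref{cl:units}, $G$ is closed and each full set contains exactly two live edges, $xy$ and $xz$.
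Thus $G$ is a chain system with one chain for each route and each $(g_1,g_2,g_3)\in\mathcal T$.
This chain starts with the edge $g_1g_2$ in the first pair of the route, and each transition replaces one end by the remaining element of the triple.
It has one edge in every pair of the route.
Which of $g_1,g_2,g_3$ sit in the two blocks of a given pair does not depend on the triple.
The number of chains is $O(N^2)=O(n^{1.38})$.

It remains to choose the ports.
Let $a=\lceil s/\log n\rceil$.
Any $ma$ consecutive rows of a route contain $a$ pairwise disjoint pairs of blocks between parts $1$ and $2$.
Choose $a$ such pairs in the first $ma$ rows, and $a$ such pairs in the last $ma$ rows.
Partition $\Omega$ into $a$ classes of size at most $\lceil N/a\rceil$.
If $g_1-g_2$ is in the $i$th class, let the ports of the chain of $(g_1,g_2,g_3)$ be its edges in the $i$th early pair and the $i$th late pair.
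Since $b$ is odd, the triple is determined by $g_1-g_2$ and any one of its entries.
So each vertex lies in $O(N/a)=O(n^{0.38}\log n)$ ports.
All ports lie in parts $1$ and $2$, which induce a bipartite graph.

The two ports of each chain are at distance $(1-o(1))m(m-1)s^2$.
By Corollary~\ref{cor:link},
\[M_k(n+o(n))\geq(1-o(1))\binom L2N^2\,m(m-1)s^2=\Bigl(1-\frac1L-o(1)\Bigr)\frac{k-3}{k-2}\cdot\frac{n^2}2.\]
As $L$ is arbitrary, the theorem follows.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

The lower bound of~\cite{HL} for $M_{r+1}^r(n)$ is a fraction of $\binom nr$ that decays exponentially in $r$.
By Theorem~\ref{thm:hyper}, the true fraction tends to $1$, because $\pi(K_{r+1}^{(r)}-e)=1-\Theta(1/r)$.
The upper bound $1-2/(r+1)$ on this density follows by averaging over $(r+1)$-sets.
For the lower bound we use a theorem of Pikhurko~\cite{Pik}: there is an absolute constant $C$ such that, for all $n>j\geq1$, some $j$-graph on $[n]$ of density at most $C/j$ has an edge inside every $(j+1)$-set.
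Take $j=\lfloor(r-1)/2\rfloor$, permute the vertices of this $j$-graph at random, and delete from $K_n^{(r)}$ every $r$-set whose $j$ smallest or $j$ largest elements form one of its edges.
Every $(r+1)$-set loses at least two edges, and the expected proportion deleted is at most $2C/j$.

We have made no attempt to optimise the error terms.
For graphs, where the main term is explicit, it is natural to ask for the next one.

\begin{problem}
For $k\geq5$, determine the order of magnitude of $M_k(n)-\frac{k-3}{k-2}\binom n2$.
\end{problem}

The bound of~\cite{LNPS} holds for every $r$-graph $H$, in the form $M_H(n)\leq(\min_{e\in E(H)}\pi(H-e)+o(1))\binom nr$.
Among cliques, it is asymptotically wrong only for the graph $K_4$.
It also fails to be tight for $H=K_4^{(3)}-e$, whose running time is linear~\cite{EJKL}, only if the corresponding Tur\'an density is positive; this density is zero, so that example gives no obstruction.
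It would be interesting to know how far our results extend beyond cliques.

\begin{problem}
For which $r$-graphs $H$ is $M_H(n)=(\min_{e\in E(H)}\pi(H-e)+o(1))\binom nr$?
In particular, does this hold for $H=K_5^{(3)}-e$, whose running time is cubic by~\cite{EJKL}?
\end{problem}

\end{document}
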